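\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sel}{\mathcal S}
\newcommand{\Ext}{\mathcal S^{\sharp}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Krull monoids in the extended Selberg class]{Krull monoids in the extended Selberg class: \\ a realization theorem and sets of lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

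\keywords{Selberg class, extended Selberg class, primitive functions, Krull monoids, sets of lengths}
\subjclass[2020]{11M41, 20M13, 13F05}

\begin{abstract}
The Selberg class $\Sel$ and the extended Selberg class $\Ext$ are atomic monoids. We show that every reduced commutative Krull monoid of cardinality at most the continuum is isomorphic to a submonoid of $\Sel$ which, up to constant factors, is divisor-closed in $\Ext$. Consequently, for every finite non-empty set $\Lambda$ of integers greater than one there is a function whose factorizations into primitive functions, in either class, have precisely the lengths in $\Lambda$. In particular, factorization is unique in neither class, even if factors of degree zero are disregarded. We also show that $\Sel$ has no prime elements and that neither class is a Krull monoid.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Se} introduced an axiomatic class $\Sel$ of $L$-functions. It is a commutative monoid, and its atoms are called primitive functions. Conrey and Ghosh \cite{CG} showed that every member of $\Sel$ is a product of primitive functions, and they derived the uniqueness of this factorization from Selberg's conjectures. Uniqueness has since been a conjecture in its own right (see \cite[Section 3.1]{Pe}, and \cite{Mu} for its connection with Artin's conjecture). Kaczorowski and Perelli \cite{KP99} introduced the extended class $\Ext$, where neither the Euler product nor the Ramanujan bound is required, and they proved that factorizations exist there too \cite{KPa}. We know of no published answer to the question of uniqueness in either class.

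Kaczorowski, Molteni and Perelli \cite{KMP} found non-unique factorizations in the semigroup generated by the Hecke $L$-functions of finite order. This does not decide the question, because an atom of that semigroup need not be primitive in $\Sel$. Indeed, the main obstacle to any description of the arithmetic of $\Sel$ or $\Ext$ is to find \emph{all} divisors of a given function. The known proofs of primitivity rest on the classification of functions of small degree, and they reach degree three in the work of Raghunathan \cite{Ra}.

In this paper we construct a large family of functions in $\Sel$ and determine all their divisors in $\Ext$. It follows that a Krull monoid occurs as a divisor-closed submonoid of $\Sel$, or of $\Ext/\C^{\times}$, if and only if it is reduced and has cardinality at most $2^{\aleph_0}$ (Theorem \ref{main}). Hence every finite non-empty subset of $\N_{\ge 2}$ is a set of lengths in both classes (Corollary \ref{lengths}). Furthermore, no member of $\Sel$, not even the Riemann zeta function, is a prime element (Theorem \ref{noprimes}). The functions realizing Krull monoids have very large degree and have zeros off the critical line. Thus our results concern Selberg's axioms as they stand, and do not affect unique factorization among automorphic $L$-functions.

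In Section \ref{3} we construct Euler products by a fixed point argument. Their functional equations contain an extra factor $\exp(ce^{-s})$, and the real number $c$ will play the role of a divisor class. That a functional equation may have very many solutions without Euler product goes back to Hecke \cite{He}; a related phenomenon is the abundance of crystalline measures on supercritical sets, due to Kulikov, Nazarov and Sodin \cite{KNS}. In Section \ref{4} we choose the Euler products at random, in such a way that their zeros lie mostly near two vertical lines and locally resemble arithmetical progressions. In Section \ref{5} we show by counting that a divisor cannot split up these progressions. The arithmetical results follow in Section \ref{6}.

\section{Basic concepts}\label{2}

A \emph{monoid} is a commutative cancellative semigroup with identity. Let $H$ be a monoid with quotient group $\mathsf q(H)$. It is \emph{reduced} if $1$ is its only unit. For a non-unit $a \in H$, the \emph{set of lengths} $\mathsf L_H(a)$ consists of all $n$ such that $a$ is a product of $n$ atoms, and for units we put $\mathsf L_H(a)=\{0\}$. A submonoid $H' \subset H$ is \emph{divisor-closed} if $a,b\in H$ and $ab \in H'$ imply $a,b \in H'$. In that case $\mathsf L_{H'}(a)=\mathsf L_H(a)$ for all $a\in H'$.

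A monoid is \emph{$v$-noetherian} if ascending chains of divisorial ideals become stationary, and it is a \emph{Krull monoid} if in addition it is completely integrally closed. We need two classical facts (see \cite{GHK}, or \cite[Theorem 4.13 and Proposition 3.13]{Ge}).
\begin{itemize}
\item A reduced monoid $H$ is Krull if and only if it can be embedded in some $\N_0^{(P)}$ such that $H=\mathsf q(H)\cap \N_0^{(P)}$.
\item In a $v$-noetherian monoid, a descending chain of divisorial ideals with non-empty intersection becomes stationary.
\end{itemize}

We write $s=\sigma+it$ and $f^*(s)=\overline{f(1-\bar s)}$. The class $\Ext$ consists of all functions $F\ne0$ with the following properties.
\begin{enumerate}
\item[(S1)] $F(s)=\sum_{n\ge1}a(n)n^{-s}$ converges absolutely for $\sigma>1$.
\item[(S2)] $(s-1)^mF(s)$ is entire of finite order for some $m\in\N_0$.
\item[(S3)] For some $Q>0$, $\lambda_j>0$ and $\mu_j$ with $\re\mu_j\ge0$, the function $\Phi(s)=Q^s\prod_{j=1}^l\Gamma(\lambda_js+\mu_j)F(s)$ equals $\Phi^*$ up to a constant of modulus one.
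\end{enumerate}
The class $\Sel$ consists of those $F\in\Ext$ which also satisfy the following.
\begin{enumerate}
\item[(S4)] $a(n)\ll_\varepsilon n^{\varepsilon}$ for every $\varepsilon>0$.
\item[(S5)] $\log F(s)=\sum b(n)n^{-s}$, where $n>1$ runs over prime powers and $b(n)\ll n^{\vartheta}$ for some $\vartheta<1/2$.
\end{enumerate}
The \emph{degree} $d_F=2\sum\lambda_j$ is additive, and $d_F\ge1$ for all $F\in\Sel\setminus\{1\}$ by \cite{CG}. Thus $\Sel$ is reduced and its sets of lengths are finite and non-empty. The unit group of $\Ext$ is $\C^\times$, since its members of degree zero are Dirichlet polynomials \cite{KP99}.

\section{Euler products with a prescribed functional equation}\label{3}

We start with two lemmas on short intervals. The first one replaces a point mass by a measure supported on the primes. The second one will show that composite numbers form only a small perturbation. The letter $p$ denotes prime numbers.

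\begin{lemma}\label{quad}
For a sufficiently large constant $y_0$ there are real numbers $q(y,p)$, Borel measurable in $y>0$ and vanishing unless $y\ge y_0$ and $y\le p\le y+y^{9/10}$, such that for $y\ge y_0$ and $|\sigma|\le4$ we have
\[
q(y,p)\ll \frac{\log y}{y^{9/10}},\qquad \sum_p|q(y,p)|\ll1,\qquad y^{-s}-\sum_pq(y,p)p^{-s}\ll |s|^{50}y^{-\sigma-5}.
\]
\end{lemma}

\begin{proof}
Divide $[y,y+y^{9/10}]$ into $100$ equal intervals and keep every second one. The prime number theorem holds in intervals $[x,x+h]$ with $x^{2/3}\le h\le x$ (see \cite{Hu}), so each of them contains $\gg y^{9/10}/\log y$ primes. Choose primes $p_1,\dots,p_{50}$, one from each interval. By Lagrange interpolation there are $l_j\in\R$ with $f(\log y)=\sum_jl_jf(\log p_j)$ for all polynomials $f$ of degree less than $50$. The nodes are $\gg y^{-1/10}$ apart and lie within $y^{-1/10}$ of $\log y$, whence $l_j\ll1$. Let $q(y,\cdot)$ be the average of these weights over all choices of the primes. The first two bounds are immediate, and the third follows from Taylor's formula for $u\mapsto e^{-su}$ at $u=\log y$.
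\end{proof}

\begin{lemma}\label{short}
Let $g$ be the completely multiplicative function with $g(p)=1/(4\log p)$. Then for large $x$ we have $\sum_{x-x^{9/10}\le n\le x}g(n)\ll x^{9/10}(\log x)^{-2}$.
\end{lemma}

\begin{proof}
First consider the numbers $n=pm$ with $p\ge\sqrt x$. For given $m\le\sqrt x$, the Brun--Titchmarsh inequality leaves $\ll x^{9/10}/(m\log x)$ choices for $p$. Since $g(p)\ll1/\log x$ and $\sum_m g(m)/m<\infty$, their contribution is admissible. Any other $n$ in the interval has $j\ge2$ prime factors, counted with multiplicity, and since $n\ge x^{3/4}$, the two largest are at least $x^{1/(4j)}$. Hence $g(n)\le(j/\log x)^2(4\log2)^{2-j}\ll(\log x)^{-2}$.
\end{proof}

From now on $k=10^6$. For $c\in\R$ and $Q\ge1$ we put
\[
\gamma(s)=Q^s\Gamma(s+3)^k,\qquad B_c(s)=\exp(ce^{-s}),\qquad \chi=\frac{(\gamma B_c)^*}{\gamma B_c}.
\]
Then $\chi\chi^*=1$ and $\chi(1/2)=1$. The function $\chi$ is holomorphic for $\sigma<4$ and has no zeros in $-3<\sigma<4$. Stirling's formula gives
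\begin{equation}\label{stirling}
|\chi(s)|\asymp_c Q^{1-2\sigma}(1+|t|)^{k(1-2\sigma)}\qquad(-2\le\sigma\le3).
\end{equation}
Let $\mathcal V$ be the Banach space of continuous functions $\nu\colon(0,\infty)\to\C$ with
\[
\|\nu\|=\sup_{y>0}\frac{|\nu(y)|}{\min\{y^2,(\log(y+2))^{-2}\}}<\infty .
\]
If $f(s)=\int_0^\infty\nu(y)y^{-s}\,dy$ for $1<\sigma<3$, where $\nu\in\mathcal V$, then we write $\nu=f^\vee$.

\begin{definition}
A \emph{seed} is a meromorphic function $w$ on $-3<\sigma<4$ such that $w=\chi w^*$, $w^\vee\in\mathcal V$ exists, $w$ has only finitely many poles, all in $0<\sigma<1$, and $w$ grows at most polynomially as $|t|\to\infty$ in $-2\le\sigma\le3$.
\end{definition}

\begin{proposition}\label{exist}
There is an $\varepsilon_0>0$, and for every $c\in\R$ there is a $Q=Q(c)\in\N$, such that for every seed $w$ with $\|w^\vee\|\le\varepsilon_0$ there is an Euler product
\[
Y(s)=\prod_p\big(1-a(p)p^{-s}\big)^{-1}=\sum_{n\ge1}a(n)n^{-s},\qquad |a(p)|\le 1/2,
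\]
with the following properties.
\begin{enumerate}
\item $Y$ is meromorphic on $\C$, it has the same poles as $w$, with the same orders, and $Y=\chi Y^*$.
\item $E=Y-w$ is holomorphic and $E(s)\ll_c(1+|t|)^{50}$ for $1/2\le\sigma\le5/2$, uniformly in $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a sequence $a=(a(p))_p$ put $\|a\|=\sup_p|a(p)|\log p$, and extend $a$ to a completely multiplicative function. Let $0<r\le1/8$, to be fixed below. We equip the pairs $(a,\nu)$, where $\nu\in\mathcal V$, with the norm $\max\{\|a\|,\|\nu\|/r\}$, and denote by $\mathcal X$ the closed ball of radius $r$. To $(a,\nu)\in\mathcal X$ we attach
\[
\mu=\sum_{n\ \mathrm{composite}}a(n)\delta_n-\nu(y)\,dy,\qquad R(s)=\int_0^\infty\Big(y^{-s}-\sum_pq(y,p)p^{-s}\Big)\,d\mu(y),
\]
where $\delta_n$ is the unit mass at $n$. By Lemma \ref{quad}, $R$ is holomorphic in $-4<\sigma<3$. We assert that $(a,\nu)\mapsto(a',\nu')$, where
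\[
a'(p)=-\int_0^\infty q(y,p)\,d\mu(y),\qquad \nu'=\big(\chi(1+R^*)\big)^\vee+w^\vee,
\]
is a contraction of $\mathcal X$.

Let $(\wt a,\wt\nu)\in\mathcal X$ have distance $\Delta$ from $(a,\nu)$. If $n$ has $j\ge2$ prime factors, then
\[
|a(n)-\wt a(n)|\le jr^{j-1}4^jg(n)\Delta\le32rg(n)\Delta .
\]
Moreover, $\|\nu-\wt\nu\|\le r\Delta$. If $q(y,p)\ne0$, then $p-p^{9/10}\le y\le p$. Thus Lemmas \ref{quad} and \ref{short} yield, with absolute constants,
\begin{equation}\label{lip}
\|a'-\wt a'\|\ll r\Delta,\qquad R(s)-\wt R(s)\ll r\Delta(1+|t|)^{50}\quad(-2\le\sigma\le5/2).
\end{equation}
We fix $r$ so small that $\|a'-\wt a'\|\le\Delta/2$. For $3/4\le\sigma\le3$, we infer from \eqref{stirling} and \eqref{lip} that
\[
\chi(R^*-\wt R^*)\ll_cQ^{-1/2}r\Delta(1+|t|)^{-2}.
\]
Taking the inverse Mellin integral on the lines $\sigma=3/4$ and $\sigma=3$, we get
\[
\nu'(y)-\wt\nu'(y)\ll_cQ^{-1/2}r\Delta\min\{y^{-1/4},y^2\}.
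\]
In the same way we see that $\nu'\in\mathcal V$ is well defined and that $\|\chi^\vee\|\ll_cQ^{-1/2}$. Put $\varepsilon_0=r^2/4$. If $Q$ is large, then our map has Lipschitz constant $1/2$, and the image $(0,\chi^\vee+w^\vee)$ of the origin has norm at most $r/2$. This proves the assertion.

Let $(a,\nu)$ be the fixed point. For $1<\sigma<3$ we may integrate the terms of $R$ separately, and $a=a'$ gives $R(s)=Y(s)-1-\int_0^\infty\nu(y)y^{-s}\,dy$. Since $\nu=\nu'$, it follows that
\[
Y=(1+R)+\chi(1+R)^*+w .
\]
The right side is meromorphic in $-2<\sigma<3$ and is invariant under $f\mapsto\chi f^*$. Hence $Y=\chi Y^*$ in this strip, and this equation continues $Y$ holomorphically to $\sigma<0$. The bound for $E$ follows from \eqref{stirling} and from \eqref{lip} with $(\wt a,\wt\nu)=0$.
\end{proof}

We fix the numbers $Q(c)$, and we call $c$ the \emph{class} of $Y$.

\begin{lemma}\label{inS}
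Let $F\in\Sel$, and let $Y_1,\dots,Y_n$ be functions as in Proposition \ref{exist} whose classes have sum zero. If $FY_1\cdots Y_n$ has no pole other than $s=1$, then it lies in $\Sel$.
\end{lemma}

\begin{proof}
Axioms (S1), (S4) and (S5) are clear. If $Y$ has class $c$, then $Z=B_cY$ satisfies $\gamma Z=(\gamma Z)^*$. It is bounded for $\sigma\ge2$ and grows polynomially in $-1\le\sigma\le2$, so it has finite order. Since $Y_1\cdots Y_n=Z_1\cdots Z_n$, we obtain (S2) and (S3).
\end{proof}

\section{A random family and its zeros}\label{4}

Throughout Sections \ref{4} and \ref{5} we fix $c\in\R$ and
\[
\beta\in\mathcal I=\Big(1-\frac{0.51}{k},\,1-\frac{0.5}{k}\Big).
\]
Let $\omega=(\omega_j)_{j\in\Z}$ be independent random variables, uniformly distributed in $[-1,1]$. Implied constants may depend on $c$ and $\beta$, but not on $\omega$. With the branch $\chi^{1/2}(1/2)=1$ we put
\[
\psi(s)=\sum_{j\in\Z}\omega_je^{(s-1/2-ij)^2},\qquad w_\omega(s)=\chi(s)^{1/2}\big((s+3)(4-s)\big)^{k(2\beta-1)/4}e^{\psi(s)} .
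\]
Then $\psi=\psi^*$ is bounded in vertical strips, $w_\omega$ is holomorphic in $-3<\sigma<4$, and $w_\omega=\chi w_\omega^*$. For $-2\le\sigma\le3$ we have
\begin{equation}\label{wsize}
|w_\omega(s)|\asymp(1+|t|)^{k(\beta-\sigma)},\qquad \frac{w_\omega'}{w_\omega}(s)=-k\log(1+|t|)+O(1).
\end{equation}
The parameter $T$ runs through the large powers of $2$, and $L=\log T$.

\begin{lemma}\label{seed}
Almost surely, $w_\omega$ is a seed.
\end{lemma}

\begin{proof}
Choose $\sigma_0<1$ with $\alpha=k(\sigma_0-\beta)>1/2$, and for $v\in\R$ put
\[
I_T(v)=\int_T^{2T}w_\omega(\sigma_0+it)e^{ivt}\,dt .
\]
By Stirling's formula, the expectation of $w_\omega(\sigma_0+it)$ is
\[
t^{-\alpha}e^{-ikt\log t+ibt}\,\Pi(t)+O(t^{-\alpha-1}),
\]
where $b\in\R$ and $\Pi$ is the product of two smooth periodic functions, coming from $B_c$ and from the expectation of $e^\psi$. We expand both into absolutely convergent Fourier series. Van der Corput's second derivative test \cite[Lemma 4.5]{Ti} then shows that the expectation of $I_T(v)$ is $O(T^{1/2-\alpha})$, uniformly in $v$.

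Changing $\omega_j$ changes $I_T(v)$ by $O\big(T^{-\alpha}\int_T^{2T}e^{-(t-j)^2}dt\big)$, and the squares of these bounds have sum $O(T^{1-2\alpha})$. By the bounded differences inequality \cite{Mc}, $I_T(v)$ deviates from its expectation by more than $T^{1/2-\alpha}L$ with probability $O(T^{-5})$. We apply this to all $v\in T^{-2}\Z\cap[-T,T]$ and note that $I_T'(v)\ll T^{2-\alpha}$. For $|v|>T$, integration by parts gives $I_T(v)\ll T^{-\alpha}L$. Hence, by the Borel--Cantelli lemma, almost surely $\sup_v|I_T(v)|\ll T^{1/2-\alpha}L$ for all large $T$. Negative $t$ are treated in the same way.

These bounds are summable over $T$. Moving the line of integration in $\frac1{2\pi i}\int_{(2)}w_\omega(s)y^{s-1}ds$ to $\sigma=\sigma_0$ and to $\sigma=3$, we see that almost surely this integral is bounded by a constant multiple of $\min\{y^{\sigma_0-1},y^2\}$. So it lies in $\mathcal V$, and by Mellin inversion and analytic continuation it is $w_\omega^\vee$.
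\end{proof}

We fix $\varepsilon>0$ such that $\Omega=\{\omega\mid \varepsilon\|w_\omega^\vee\|\le\varepsilon_0\}$ has positive probability. For $\omega\in\Omega$ we apply Proposition \ref{exist} to $w=\varepsilon w_\omega$ and obtain an entire function $Y=Y_\omega=E+w$.

\begin{definition}
The numbers $\tau=T+jL$, where $j\in\Z$ and $0\le j\le T/L$, are called \emph{centres}. Put $\eta=10^{-4}$. A centre $\tau$ is \emph{regular} (for $Y$) if $L^{-2}\le|E(s)|\le L^2$ whenever $1-4\eta\le\sigma\le5/4$ and $|t-\tau|\le5L$.
\end{definition}

The next proof uses the mollifier familiar from zero density estimates \cite[Chapter IX]{Ti}.

\begin{lemma}\label{regular}
Let $\omega\in\Omega$.
\begin{enumerate}
\item There is a Dirichlet polynomial $A(s)=\sum_{n\le T^{301}}a_T(n)n^{-s}$ with $|a_T(n)|\le1$ such that $E(s)=A(s)+O(T^{-25})$ for $3/4\le\sigma\le5/4$ and $T/2\le t\le3T$.
\item All but $O(T/L^2)$ centres are regular.
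\end{enumerate}
\end{lemma}

\begin{proof}
1. With $N=T^{300}$ we have
\[
\sum_{n\ge1}a(n)e^{-n/N}n^{-s}=\frac1{2\pi i}\int_{\re(s+z)=5/2}Y(s+z)\Gamma(z)N^z\,dz .
\]
By \eqref{wsize}, the summand $w$ of $Y$ contributes $O(N^2T^{-k})$. For the summand $E$ we move the line to $\re(s+z)=1/2$ and obtain $E(s)+O(T^{50}N^{-1/4})$. Thus we may take $a_T(n)=a(n)$ for $n\le T$ and $a_T(n)=a(n)e^{-n/N}$ for $T<n\le T^{301}$.

2. Let $M$ be the sum of the terms with $n\le T$ in the Dirichlet series of $1/Y$. Its coefficients are bounded by $1$. Those of $AM-1$ are bounded by the divisor function and are supported in $T<n\le T^{302}$. For a Dirichlet polynomial $P=\sum x_nn^{-s}$, let $|P|_\tau$ be its maximum modulus on the rectangle in the definition of regularity. The mean value theorem $\int_0^{3T}|P(\sigma+it)|^2dt\ll\sum|x_n|^2n^{-2\sigma}(T+n)$ of \cite{MV}, together with the subharmonicity of $|P|^2$ on discs of radius $\eta$, gives
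\[
\sum_\tau|P|_\tau^2\ll\sum_n|x_n|^2n^{-2+10\eta}(T+n).
\]
The right side is $O(T)$ for $P=A$ and $P=M$, and it is $O(T^{1/2})$ for $P=AM-1$. So all but $O(T/L^2)$ centres satisfy $|A|_\tau\le L$, $|M|_\tau\le L$ and $|AM-1|_\tau\le1/2$. For these we have $1/(2L)\le|A|\le L$ on the rectangle, and they are regular by 1.
\end{proof}

\begin{lemma}\label{zeros}
Let $\tau$ be regular, and let $\xi$ be a branch of $\log(-E/w)$ on the rectangle $1-3\eta\le\sigma\le9/8$, $|t-\tau|\le4L$. Then
\begin{equation}\label{xi}
\xi'(s)=kL+O(\log L).
\end{equation}
The zeros of $Y$ with $\sigma\ge1/2$ and $|t-\tau|\le4L$ are simple and have real part $\beta+O(L^{-1}\log L)$. Ordered by their ordinates, they are the points $\rho_n$ with $\xi(\rho_n)=2\pi in$, where $n$ runs through an interval of integers. Every $t$ with $|t-\tau|\le4L$ is within $O(1/L)$ of one of their ordinates.
\end{lemma}

\begin{proof}
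There are no zeros with $\sigma>1$. There are none with $1/2\le\sigma\le1-2\eta$, because there $|w|\gg T^{199}$ and $E\ll T^{50}$. The gradient estimate for the harmonic function $\log|E|$ gives $E'/E\ll\log L$ on the rectangle. Now \eqref{wsize} implies \eqref{xi} and $\re\xi(s)=kL(\sigma-\beta)+O(\log L)$. Hence for every $t$ the equation $\re\xi(\sigma+it)=0$ has exactly one solution $\sigma$, and along the resulting curve $\im\xi$ has derivative $(1+o(1))kL$ with respect to $t$. Since $Y=E(1-e^{-\xi})$, the assertions follow.
\end{proof}

\section{Rigidity of the zeros}\label{5}

Our aim is to choose $\omega$ such that, near most centres, a divisor has the same order at all the zeros $\rho_n$. For divisors in $\Ext$ we have no information on the coefficients beyond absolute convergence, and the following definition records what will be used.

\begin{definition}
Let $K\ge3$ be an integer. A meromorphic function $U\ne0$ on $\C$ is \emph{$K$-admissible} if the following two conditions hold.
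\begin{enumerate}
\item[(A1)] $(U'/U)(s)=\sum_{n\ge2}\lambda(n)n^{-s}$ converges absolutely for $\sigma>1$, and we have $\sum|\lambda(n)|n^{-1-0.01/k}\le K$.
\item[(A2)] For $t\ge K$ and $-1\le\sigma\le2$ we have, summing over $|\im\rho-t|\le1$,
\[
\sum_\rho|\ord_\rho U|\le K\log t,\qquad \Big|\frac{U'}{U}(s)-\sum_\rho\frac{\ord_\rho U}{s-\rho}\Big|\le K\log t .
\]
\end{enumerate}
Let $U$ be $K$-admissible. A centre $\tau$ is \emph{clean} for $(Y,U,K)$ if it is regular for $Y$ and if every zero or pole $\rho$ of $U$ with $\re\rho\ge\beta-1/K$ and $|\im\rho-\tau|\le3L$ is a zero of $Y$ and satisfies $|\ord_\rho U|\le K$. It is \emph{bad} if it is clean and the orders of $U$ at the zeros $\rho_n$ with $|\im\rho_n-\tau|\le L$ are not all equal.
\end{definition}

In this section, implied constants may depend on $K$ but not on $U$. We put
\[
W(u)=\exp\big(-(u-0.1)^{-2}-(0.9-u)^{-2}\big)\quad(0.1<u<0.9),
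\]
$W(u)=0$ otherwise, and $h(z)=\int W(u)e^{uz}du$. Cauchy's estimates give $|W^{(j)}|\le C^{j+1}j^{3j/2}$ for some $C$. Hence repeated integration by parts shows that, for some $c_0>0$,
\begin{equation}\label{hdecay}
h(z)\ll\max\{e^{0.1\re z},e^{0.9\re z}\}\exp(-c_0|z|^{2/3}).
\end{equation}
To a $K$-admissible function $U$ we attach the Dirichlet polynomial
\[
D(s)=\sum_n\lambda(n)W\Big(\frac{\log n}{kL}\Big)n^{-s}.
\]

\begin{lemma}\label{explicit}
Let $\tau$ be clean for $(Y,U,K)$, and put $m_n=\ord_{\rho_n}U$. There are $t_\pm=\tau\pm2L+O(1)$ such that, uniformly for $|t-\tau|\le L+1$ and $|\sigma-\beta|\le1/(4K)$,
\[
\frac{D(s)}{kL}=\sum_{t_-<\im\rho_n<t_+}m_nh\big(kL(\rho_n-s)\big)+o(1).
\]
\end{lemma}

\begin{proof}
By Fourier inversion, the left side is $\frac1{2\pi i}\int_{(2)}(U'/U)(z)h(kL(z-s))\,dz$. By (A2) we can choose $t_\pm$ at distance $\gg1/L$ from the ordinates of all zeros and poles of $U$. We move the part of the line between these heights to $\re z=\beta-1/(2K)$. Since $\tau$ is clean, the residues give the stated sum, and $U'/U\ll L^2$ on the new contour. By \eqref{hdecay}, the left vertical segment contributes $O(L^3T^{-k/(40K)})$. On the rest of the contour we have $|kL(z-s)|\gg L^2$, and its contribution is at most $T^{O(1)}\exp(-c_1L^{4/3})$ for some $c_1>0$.
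\end{proof}

Put $\beta_0=1-0.52/k$. Let $\mathcal P_T$ be the set of Dirichlet polynomials $\sum_{n\le T^k}x_nn^{-s}$ with $\sum|x_n|n^{-\beta_0}\le T^{0.48}$. For large $T$ it contains the polynomial $A$ of Lemma \ref{regular}. It also contains $D$, because by (A1) the corresponding sum is at most $KT^{0.9\cdot0.53}$. The next lemma is an instance of Maurey's sampling argument \cite{Pi}.

\begin{lemma}\label{net}
For large $T$, the set $\mathcal P_T$ can be partitioned into at most $\exp(T^{0.99})$ cells such that any two members of a cell differ by at most $L^{-3}$ on the rectangle $\beta_0\le\sigma\le2$, $0\le t\le3T$.
\end{lemma}

\begin{proof}
Every $P\in\mathcal P_T$ is a convex combination of the functions $2T^{0.48}i^ln^{\beta_0-s}$, where $0\le l\le3$ and $n\le T^k$. Take the average of $J=\lceil T^{0.98}\rceil$ independent samples from this combination. By Hoeffding's inequality, at a given point of the rectangle it differs from $P$ by more than $L^{-3}/4$ with probability at most $\exp(-T^{0.01})$. A grid of mesh $1/T$ has $O(T^3)$ points, and the derivatives of all functions involved are $O(T^{0.48}L)$. So some average is within $L^{-3}/2$ of $P$ on the whole rectangle. There are at most $(4T^k)^J\le\exp(T^{0.99})$ averages.
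\end{proof}

The second half of the next proof is a simple case of the principle, due to Szeg\H{o} and Helson \cite{Hel}, that a sequence with finitely many values and a spectral gap is periodic.

\begin{lemma}\label{sequences}
Let $(m_n)_{n\in\Z}$ and $(\wt m_n)_{n\in\Z}$ be bounded sequences of integers, and let $\delta\in\C$ with $\im\delta\notin2\pi\Z$. If
\[
\sum_nm_nh(2\pi in-iy)=\sum_n\wt m_nh(2\pi in+\delta-iy)\qquad\text{for all }y\in\R,
\]
then $(m_n)$ is constant.
\end{lemma}

\begin{proof}
Consider the periodic distributions $\Theta=\sum m_ne^{2\pi inu}$ and $\wt\Theta=\sum\wt m_ne^{2\pi inu}$. By assumption, $W\Theta$ and $We^{\delta u}\wt\Theta$ have the same Fourier transform. Thus $\Theta=e^{\delta u}\wt\Theta$ on $(0.1,0.9)$. Replacing $u$ by $1-u$ and conjugating, we also get $\Theta=e^{\bar\delta(1-u)}\wt\Theta$ there. The quotient of the two exponentials has argument $\im\delta$, so their difference has no zero. Hence $\wt\Theta$ and $\Theta$ vanish on $(0.1,0.9)$.

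Choose a smooth $1$-periodic function $\varphi$, supported in $[-1/8,1/8]+\Z$ and equal to $1$ near the support of $\Theta$. The sequence of $j$-th differences of $(m_n)$ is the convolution of $(m_n)$ with the Fourier coefficients of $\varphi(u)(1-e^{2\pi iu})^j$. Their $\ell^1$-norm is bounded by a multiple of the $C^2$-norm of this function, and hence it is $O\big(j^2(2\sin\frac\pi8)^j\big)=o(1)$. So for large $j$ the $j$-th differences, being integers, vanish. Therefore $m_n$ is a bounded polynomial in $n$.
\end{proof}

\begin{lemma}\label{compare}
Fix $K$ and $\kappa>0$, and let $T$ be sufficiently large. Let $\omega,\wt\omega\in\Omega$, and let $U,\wt U$ be $K$-admissible. Suppose that $A,\wt A$ lie in a common cell, that $D,\wt D$ lie in a common cell, and that $\tau$ is clean for both $(Y,U,K)$ and $(\wt Y,\wt U,K)$. If $\rho=\rho_n$ satisfies $|\im\rho-\tau|\le L$ and $\ord_{\rho_n}U\ne\ord_{\rho_{n+1}}U$, then
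\begin{equation}\label{phase}
\operatorname{dist}\big(\im\wt\psi(\rho)-\im\psi(\rho),\,2\pi\Z\big)\le\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Assume that there are counterexamples with $T\to\infty$. We have $\wt E(\rho)-E(\rho)\ll L^{-3}$ and $|E(\rho)|\ge L^{-2}$. Since $e^{\wt\xi-\xi}=(\wt E/E)e^{\psi-\wt\psi}$, we may choose the branches, and number the zeros accordingly, such that
\[
\xi(\rho)=0,\qquad \wt\xi(\rho)=-\delta_T,\qquad \delta_T=\wt\psi(\rho)-\psi(\rho)+o(1).
\]
Along a subsequence, $\delta_T$ tends to some $\delta$ with $\im\delta\notin2\pi\Z$, and for each $n\in\Z$ the orders $m_n=\ord_{\rho_n}U$ and $\wt m_n=\ord_{\wt\rho_n}\wt U$ are eventually independent of $T$. Note that $m_0\ne m_1$. By \eqref{xi},
\[
kL(\wt\rho_n-\rho)=(2\pi in+\delta_T)\big(1+O(L^{-1}\log L)\big).
\]
The real part of this number is $O(1)$ if $|n|\le L/\log L$, and it is always $O(\log L)$ by Lemma \ref{zeros}. Hence it is $O(\log(2+|n|))$. The same holds for $kL(\rho_n-\rho)$, with $0$ in place of $\delta_T$.

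Now fix $y\in\R$, and apply Lemma \ref{explicit} to $D$ and $\wt D$ at $s=\rho+iy/(kL)$, where $|D(s)-\wt D(s)|\le L^{-3}$. By \eqref{hdecay}, dominated convergence applies to both sums, and in the limit we obtain the identity of Lemma \ref{sequences}. Thus $m_0=m_1$, a contradiction.
\end{proof}

\begin{proposition}\label{rigid}
For almost all $\omega\in\Omega$ the following holds: for every $K$ and every $K$-admissible $U$, the number of bad centres for $(Y_\omega,U,K)$ is $o(T/L)$.
\end{proposition}

\begin{proof}
Fix $K$ and a rational $\theta>0$. Let $\Omega_T$ be the set of $\omega\in\Omega$ for which some $K$-admissible $U$ has at least $\theta T/L$ bad centres. By the Borel--Cantelli lemma, it suffices to show that $\Omega_T$ has outer measure at most $e^{-T/L}$ for large $T$.

For each $\omega\in\Omega_T$ choose such a $U$. The \emph{type} of $\omega$ consists of the cell of $A$, the cell of $D$ and the set of bad centres. The number of types is at most
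\[
\exp(2T^{0.99})\,2^{T/L+1}\le e^{T/L}.
\]
Fix a type and one $\omega$ of this type. Select at least $\theta T/(3L)$ bad centres with mutual distances at least $3L$, and for each of them a zero $\rho$ of $Y_\omega$ as in Lemma \ref{compare}. The ordinates of these zeros are at least $L$ apart. Given $\kappa>0$, for large $T$ every $\wt\omega$ of the same type satisfies \eqref{phase} at all of them.

We estimate the probability of these conditions on $\wt\omega$. For each selected $\rho$ choose $j(\rho)\in\Z$ with $x=\im\rho-j(\rho)\in[1/2,3/2]$. The coefficient of $\wt\omega_{j(\rho)}$ in $\im\wt\psi(\rho)$ is
\[
e^{(\re\rho-1/2)^2-x^2}\sin\big((2\re\rho-1)x\big),
\]
which lies between two positive absolute constants. The variables $\wt\omega_{j(\rho')}$ with $\rho'\ne\rho$ together contribute at most $\kappa$ if $T$ is large. So, once all unselected variables are fixed, each $\wt\omega_{j(\rho)}$ is confined to a fixed set of probability at most $C\kappa$, where $C$ is absolute. For a suitable $\kappa=\kappa(\theta)$, the type therefore has outer measure at most $(C\kappa)^{\theta T/(3L)}\le e^{-2T/L}$. Summing over the types completes the proof.
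\end{proof}

For every $c\in\R$ and $\beta\in\mathcal I$ we now fix one $\omega$ as in Proposition \ref{rigid}, and we denote the resulting entire function of class $c$ by $Y_{c,\beta}$.

\section{Arithmetic of the Selberg class and of its extension}\label{6}

We first determine the divisors of products of the functions $Y_{c,\beta}$. The last step of the proof is a local form of the argument of Murty and Murty \cite{MM} that the zeros of an $L$-function determine its coefficients.

\begin{proposition}\label{divisors}
Let $c_1,\dots,c_r\in\R$, let $\beta_1>\dots>\beta_r$ lie in $\mathcal I$, and put $Y_i=Y_{c_i,\beta_i}$.
\begin{enumerate}
\item The functions $Y_1,\dots,Y_r$ are multiplicatively independent.
\item Let $G,G_1\in\Ext$ with $GG_1=\prod Y_i^{e_i}$, where $e_i\in\N_0$. Then $G$ is a constant multiple of $\prod Y_i^{m_i}$ for some integers $0\le m_i\le e_i$ with $\sum m_ic_i=0$.
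\end{enumerate}
\end{proposition}

\begin{proof}
1. For large $T$ there is a centre which is regular for all $Y_i$. Near it, by Lemma \ref{zeros}, the zeros of the $Y_i$ with $\sigma\ge1/2$ are simple and form pairwise disjoint non-empty sets.

2. Since $1/G=G_1\prod Y_i^{-e_i}$, each of the functions $G,Y_1,\dots,Y_r$ is, together with its reciprocal, an absolutely convergent Dirichlet series in $\sigma>1$. By the functional equations and the Phragm\'en--Lindel\"of principle, they grow polynomially in vertical strips, and their zeros of large height lie in $0\le\sigma\le1$. Thus (A2) holds for them, with some $K$, by Jensen's formula and Landau's lemma \cite[\S3.9, Lemma $\alpha$, and Theorem 9.6(A)]{Ti}. We choose $K$ so large that the finitely many functions
\[
U_m=G\big/\prod Y_i^{m_i}\qquad(0\le m_i\le e_i)
\]
are $K$-admissible, that $K\ge e_i$ for all $i$, and that $2/K<\beta_i-\beta_{i+1}$ for all $i<r$. We continue with the following assertion.

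\begin{enumerate}
\item[{\bf A.}] For all large $T$ there are a centre $\tau_0$ and a tuple $m$ such that $U_m$ has no zero or pole with $|t-\tau_0|\le L$.
\end{enumerate}

\emph{Proof of} {\bf A}. By Lemma \ref{regular} and Proposition \ref{rigid}, there are $6r+1$ consecutive centres which are regular for every $Y_i$ and bad for none of the triples $(Y_i,U_m,K)$. Let $\tau_0$ be the middle one. We show by induction on $j$ that $G$ has one and the same order $m_j\le e_j$ at all zeros of $Y_j$ with $\sigma\ge1/2$ and $|t-\tau_0|\le(3(r-j)+1)L$.

Suppose this holds for all $i<j$, and put $U=G/\prod_{i<j}Y_i^{m_i}$. Let $\tau$ be a centre with $|\tau-\tau_0|\le3(r-j)L$. In the region $\sigma\ge1/2$, $|t-\tau|\le3L$, the function $U$ is holomorphic, and each of its zeros is a zero of some $Y_i$ with $i\ge j$ and has order at most $e_i$. For $i>j$ these zeros lie to the left of $\beta_j-1/K$. Hence $\tau$ is clean for $(Y_j,U,K)$. As it is not bad, the order of $U$, which equals that of $G$, is constant on the zeros of $Y_j$ with $\sigma\ge1/2$ and $|t-\tau|\le L$. These sets of zeros overlap for neighbouring centres, and the induction is complete. So $U_m$ has no zero or pole with $\sigma\ge1/2$ and $|t-\tau_0|\le L$. By the functional equations it has none with $\sigma<1/2$ either. This proves {\bf A}.

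Some tuple $m$ occurs in {\bf A} for infinitely many $T$. We fix it, and put
\[
c=\sum m_ic_i,\qquad V=U_m/B_c=G\big/\prod(B_{c_i}Y_i)^{m_i},\qquad f=(V'/V)'.
\]
For $\sigma>1$ we have an absolutely convergent expansion $f(s)=\sum_uv(u)e^{-us}$. Here $u$ runs through the discrete set consisting of $1$ and of the numbers $\log n$ with $n\ge2$. Since $e\notin\N$, we have $v(1)=-c$ and $v(\log n)=-\lambda(n)\log n$, where $\lambda$ belongs to $U_m$. It remains to show that $v(u_0)=0$ for every $u_0$ in this set.

Up to an exponential factor $e^{as+b}$, the function $V/V^*$ is a quotient of products of gamma functions. Hence $f=f^*+O(1/t)$ on $\sigma=-1/2$ as $t\to\infty$. By {\bf A}, (A2) and Cauchy's estimate, $f$ is holomorphic and $O(L)$ on the rectangle $-1/2\le\sigma\le3/2$, $|t-\tau_0|\le L/2$. We integrate $f(s)\exp\big(u_0s+(s-i\tau_0)^2/L\big)$ around it. The horizontal sides contribute $o(1)$. On the vertical sides we insert the series for $f$ and $f^*$, and extend the integrals to the whole lines, again with error $o(1)$. On any vertical line we have
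\[
\int_{-\infty}^\infty e^{xs+(s-i\tau_0)^2/L}\,dt=\sqrt{\pi L}\;e^{ix\tau_0-Lx^2/4}\qquad(x\in\R),
\]
and therefore
\[
\sum_uv(u)e^{i(u_0-u)\tau_0-L(u_0-u)^2/4}=\sum_u\overline{v(u)}e^{-u}e^{i(u_0+u)\tau_0-L(u_0+u)^2/4}+o(1).
\]
By dominated convergence, the left side tends to $v(u_0)$ and the right side tends to $0$.
\end{proof}

The next lemma extends the description of finitely generated reduced Krull monoids by linear Diophantine equations \cite{CKO}.

\begin{lemma}\label{algebra}
Let $H$ be a reduced Krull monoid with $|H|\le2^{\aleph_0}$. Then there is a family $(c_i)_{i\in I}$ of real numbers with $|I|\le2^{\aleph_0}$ such that
\[
H\cong\Big\{m\in\N_0^{(I)}\ \Big|\ \sum_{i \in I} m_ic_i=0\Big\}.
\]
\end{lemma}

\begin{proof}
Write $H=\mathsf q(H)\cap\N_0^{(P)}$. After omitting unused coordinates, we have $|P|\le2^{\aleph_0}$. Through its divisible hull, the group $\Z^{(P)}/\mathsf q(H)$ embeds in $\Q^{(J_0)}\oplus(\Q/\Z)^{(J)}$ with $|J_0|,|J|\le2^{\aleph_0}$. For $i\in P$, lift the class of the $i$-th basis vector to a vector $c_i\in\Q^{(J_0)}\oplus\Q^{(J)}$ whose $J$-coordinates are non-negative. For $j\in J$, let $c_j$ be the negative of the $j$-th basis vector. Then $m\in\N_0^{(P)}$ lies in $H$ if and only if it extends to some $m\in\N_0^{(P\sqcup J)}$ with $\sum m_ic_i=0$, and this extension is unique. It remains to embed the $\Q$-vector space $\Q^{(J_0)}\oplus\Q^{(J)}$ in $\R$.
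\end{proof}

\begin{theorem}[\bf Realization of Krull monoids]\label{main}
For a Krull monoid $H$, the following are equivalent.
\begin{enumerate}
\item[(a)] $H$ is reduced and $|H|\le2^{\aleph_0}$.
\item[(b)] $H$ is isomorphic to a monoid $H'\subset\Sel$ of entire functions such that $\C^\times H'$ is divisor-closed in $\Ext$.
\item[(c)] $H$ is isomorphic to a divisor-closed submonoid of $\Sel$.
\item[(d)] $H$ is isomorphic to a divisor-closed submonoid of $\Ext/\C^\times$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) $\Rightarrow$ (b) Take $(c_i)_{i\in I}$ as in Lemma \ref{algebra}, choose pairwise distinct $\beta_i\in\mathcal I$, and map $m$ to $\prod_iY_{c_i,\beta_i}^{m_i}$. By Lemma \ref{inS}, this defines a homomorphism $H\to\Sel$. By Proposition \ref{divisors}, it is injective and its image $H'$ has the required property.

(b) $\Rightarrow$ (c), (d) This is clear, since every member of $\Sel$ has first coefficient $1$.

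(c) or (d) $\Rightarrow$ (a) Both $\Sel$ and $\Ext/\C^\times$ are reduced, and there are only $2^{\aleph_0}$ Dirichlet series.
\end{proof}

\begin{corollary}\label{lengths}
For every finite non-empty set $\Lambda\subset\N_{\ge2}$ there is an entire function $F\in\Sel$ with $\mathsf L_{\Sel}(F)=\mathsf L_{\Ext}(F)=\Lambda$ which has no non-constant divisor of degree zero in $\Ext$. Thus the sets of lengths of $\Sel$ are precisely $\{0\}$, $\{1\}$ and the finite non-empty subsets of $\N_{\ge2}$.
\end{corollary}

\begin{proof}
By Kainrath's theorem \cite{Ka}, every such $\Lambda$ is a set of lengths in any Krull monoid with infinite class group and prime divisors in all classes. The monoid $\{m\in\N_0^{(\Z)}\mid\sum_nnm_n=0\}$ of zero-sum sequences over $\Z$ is a countable reduced example. Apply Theorem \ref{main}, and note that $\prod Y_i^{m_i}\in H'$ has degree $2k\sum m_i$.
\end{proof}

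\begin{example}
Let $n\ge2$, and let $Y_1,\dots,Y_4$ have classes $1,-1,n,-n$ and distinct parameters $\beta_i$. Then
\[
(Y_1^nY_4)\,(Y_2^nY_3)=(Y_1Y_2)^n\,(Y_3Y_4).
\]
The four functions in parentheses lie in $\Sel$, and by Proposition \ref{divisors} they are primitive in both classes. So a product of two primitive functions can also be a product of $n+1$ primitive functions, and there are primitive functions of arbitrarily large degree.
\end{example}

Finally we use seeds with poles to study the two classes as a whole.

\begin{theorem}[\bf Prime elements and divisorial ideals]\label{noprimes}~
\begin{enumerate}
\item No member of $\Sel$ is a prime element of $\Sel$ or of $\Ext$.
\item Neither $\Sel$ nor $\Ext$ is $v$-noetherian. In particular, they are not Krull monoids.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $1\ne F\in\Sel$. By the Riemann--von Mangoldt formula \cite{Se}, $F$ has $\gg T\log T$ zeros with $0\le\sigma\le1$ and $0<t\le T$. By \cite{KPb}, the number of those with real part at least $\sigma_1$, where $1/2<\sigma_1<1$, is $O_\varepsilon(T^{4(d_F+3)(1-\sigma_1)+\varepsilon})$. Using the functional equation, we find zeros $z_1,z_2,\dots$ of $F$ with $1/2\le\re z_j<1$ and distinct ordinates, such that $F$ has the same order at $z_j$ and at $1-\bar z_j$.

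Take $c=0$, and put $w=u+\chi u^*$ with $u(s)=\alpha e^{(s-z_j)^2}/(s-z_j)$. We choose $\alpha\in\{1,i\}$ such that $w$ has a pole at $z_j$. This is automatic if $\re z_j>1/2$, and otherwise the residue is $\alpha-\chi(z_j)\bar\alpha$. Then $w=\chi w^*$, and $w$ decays rapidly as $|t|\to\infty$. Taking the inverse Mellin integral on $\sigma=3$ and on a line between $\re z_j$ and $1$, we see that $w$ is a seed. Proposition \ref{exist}, applied to a small positive multiple of $w$, yields a function $C_j$ of class $0$. It has a simple pole at $z_j$, at most a simple pole at $1-\bar z_j$, and no other pole.

1. By Lemma \ref{inS}, the functions $FC_1$, $FC_2$ and $FC_1C_2$ lie in $\Sel$. Thus $F$ divides $(FC_1)(FC_2)$ in $\Sel$. It divides neither factor in $\Ext$, because $C_j\notin\Ext$.

2. Let $H$ be $\Sel$ or $\Ext$. Then $C_j\in\mathsf q(H)$, and the sets
\[
\mathfrak a_n=H\cap C_1^{-1}H\cap\dots\cap C_n^{-1}H
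\]
form a descending chain of divisorial ideals, all containing $F$. If $m$ is the order of $F$ at $z_{n+1}$, then $FC_{n+1}^m\in\mathfrak a_n$ by Lemma \ref{inS}, whereas $FC_{n+1}^{m+1}$ has a pole at $z_{n+1}$. Hence $\mathfrak a_{n+1}\ne\mathfrak a_n$ for all $n$, and $H$ is not $v$-noetherian.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CKO} S.T. Chapman, U. Krause, and E. Oeljeklaus, \emph{On Diophantine monoids and their class groups}, Pacific J. Math. \textbf{207} (2002), 125--147.

\bibitem{CG} J.B. Conrey and A. Ghosh, \emph{On the Selberg class of Dirichlet series: small degrees}, Duke Math. J. \textbf{72} (1993), 673--693.

\bibitem{Ge} A. Geroldinger, \emph{Non-commutative Krull monoids: a divisor theoretic approach and their arithmetic}, Osaka J. Math. \textbf{50} (2013), 503--539.

\bibitem{GHK} A. Geroldinger and F. Halter-Koch, \emph{Non-Unique Factorizations. Algebraic, Combinatorial and Analytic Theory}, Chapman \& Hall/CRC, 2006.

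\bibitem{He} E. Hecke, \emph{\"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung}, Math. Ann. \textbf{112} (1936), 664--699.

\bibitem{Hel} H. Helson, \emph{On a theorem of Szeg\H{o}}, Proc. Amer. Math. Soc. \textbf{6} (1955), 235--242.

\bibitem{Hu} M.N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{KMP} J. Kaczorowski, G. Molteni, and A. Perelli, \emph{Some remarks on the unique factorization in certain semigroups of classical $L$-functions}, Funct. Approx. Comment. Math. \textbf{37} (2007), 263--275.

\bibitem{KP99} J. Kaczorowski and A. Perelli, \emph{On the structure of the Selberg class, I: $0\le d\le1$}, Acta Math. \textbf{182} (1999), 207--241.

\bibitem{KPa} J. Kaczorowski and A. Perelli, \emph{Factorization in the extended Selberg class}, Funct. Approx. Comment. Math. \textbf{31} (2003), 109--117.

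\bibitem{KPb} J. Kaczorowski and A. Perelli, \emph{On the prime number theorem for the Selberg class}, Arch. Math. \textbf{80} (2003), 255--263.

\bibitem{Ka} F. Kainrath, \emph{Factorization in Krull monoids with infinite class group}, Colloq. Math. \textbf{80} (1999), 23--30.

\bibitem{KNS} A. Kulikov, F. Nazarov, and M. Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, arXiv:2306.14013.

\bibitem{Mc} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge Univ. Press, 1989, 148--188.

\bibitem{MV} H.L. Montgomery and R.C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{Mu} M.R. Murty, \emph{Selberg's conjectures and Artin $L$-functions}, Bull. Amer. Math. Soc. \textbf{31} (1994), 1--14.

\bibitem{MM} M.R. Murty and V.K. Murty, \emph{Strong multiplicity one for Selberg's class}, C. R. Acad. Sci. Paris S\'er. I \textbf{319} (1994), 315--320.

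\bibitem{Pe} A. Perelli, \emph{Converse theorems: from the Riemann zeta function to the Selberg class}, arXiv:1605.02354.

\bibitem{Pi} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. V, \'Ecole Polytechnique.

\bibitem{Ra} R. Raghunathan, \emph{Quotients of $L$-functions: degrees $n$ and $n-2$}, arXiv:2403.13895.

\bibitem{Se} A. Selberg, \emph{Old and new conjectures and results about a class of Dirichlet series}, Proceedings of the Amalfi Conference on Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, 367--385.

\bibitem{Ti} E.C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford Univ. Press, 1986.

\end{thebibliography}

\end{document}
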